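\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cnst}[thm]{Construction}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Decoding Reed--Solomon Codes from Insertions and Deletions up to Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to decode Reed--Solomon codes of constant rate from adversarial insertions and deletions (insdel errors).

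We prove that the Reed--Solomon code with evaluation points $0,1,\ldots,n-1$ over a prime field achieves list-decoding capacity in this model. At rate $R$, it can be list decoded from $(1-R-\eps)n$ deletions together with $O(n)$ insertions. Over fields of polynomial size, the running time and the list size are $n^{O(\log^2 n)}$. We use this to obtain randomly sampled $[n,k]$ Reed--Solomon codes over prime fields of size $O(n)$ that can be uniquely decoded, in the same time, from $n-2k-\eps n$ insdel errors. These codes approach the half-Singleton bound. Over fields of polynomial size, earlier decoders needed exponential time when both the rate and the fraction of errors are constant. Finally, in every characteristic, we give codes of small constant rate that can be decoded from any fixed fraction $\delta<1$ of insdel errors in time $n^{O(\log n)}$.
\end{abstract}
\thispagestyle{empty}
\newpage

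\section{Introduction}

In the classical models of coding theory, a channel may change or erase symbols, but every symbol stays in its place. Algebraic decoders depend on this. They read the $i$th received symbol as a possibly wrong value of an unknown polynomial at a known point.

A channel that inserts and deletes symbols takes this information away. After $t$ such \emph{insdel errors}, a symbol may have moved by as many as $t$ positions. When $t$ is linear in the block length, there are exponentially many ways to align the received word with the codeword. Errors of this kind arise when a receiver loses synchronization, and they are a central concern in DNA-based storage. Most efficient insdel codes deal with them by adding markers or indices, from which the alignment is reconstructed before any algebra is done.

Reed--Solomon codes have no room for markers: any $k$ symbols of a random codeword of a $k$-dimensional Reed--Solomon code are independent and uniform. Even so, Con, Shpilka and Tamo \cite{CST21} proved that, for suitable evaluation points, these codes correct as many insdel errors as any linear code can. Con, Guo, Li and Zhang \cite{CGLZ24} then showed that fields of linear size suffice to come arbitrarily close to this optimum. Both results concern the distance of the code, and both papers ask for a decoding algorithm.

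In this paper we give a decoder that works at every constant rate, over fields of linear size, and up to the information-theoretic limits. It list decodes the most basic Reed--Solomon code, with evaluation points $0,1,\ldots,n-1$, up to capacity. After a random puncturing, it becomes a unique decoder whose radius approaches the half-Singleton bound. Its running time is quasi-polynomial. We do not obtain polynomial time, which we leave open.

\subsection{Basic definitions and notation}

We write $[n]=\{1,\ldots,n\}$, and we use $\log$ and $\ln$ for the binary and the natural logarithm. The letter $p$ always denotes a prime, and integers are identified with their residues in $\Fp$. Vectors are also viewed as strings. A \emph{substring} consists of consecutive symbols, whereas a \emph{subsequence} may skip symbols.

\begin{defi}
For strings $s,s'$, let $\LCS(s,s')$ be the largest length of a common subsequence of $s$ and $s'$. Their \emph{edit distance} $\ED(s,s')$ is the least number of insertions and deletions that transform $s$ into $s'$.
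\end{defi}

The edit distance is a metric, and it satisfies the standard identity
\begin{equation}\label{eq:ed}
\ED(s,s')=|s|+|s'|-2\LCS(s,s').
\end{equation}
If $y$ is obtained from a word $c$ of length $n$ by at most $t$ deletions and any number of insertions, then $\LCS(c,y)\ge n-t$.

\begin{defi}[Reed--Solomon codes]
Let $\alpha_1,\ldots,\alpha_n$ be a sequence of distinct elements of $\Fq$, and let $1\le k\le n$. The corresponding $[n,k]_q$ RS-code consists of the words
\[
c_f=(f(\alpha_1),\ldots,f(\alpha_n)),\qquad f\in\Fq[X],\quad \deg f<k .
\]
Its rate is $k/n$. For $n\le p$, the \emph{standard} $[n,k]_p$ RS-code is the one with evaluation points $0,1,\ldots,n-1$, in this order.
\end{defi}

The \emph{Hasse derivatives} $f^{[i]}$ of a polynomial $f$ are defined by $f(X+T)=\sum_{i\ge0}f^{[i]}(X)T^i$. They satisfy
\begin{equation}\label{eq:hasse}
f^{[i]}(X+T)=\sum_{r\ge0}\binom{i+r}{i}f^{[i+r]}(X)\,T^r .
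\end{equation}
The degree of a multivariate polynomial means its total degree.

\subsection{Previous results}

Cheng, Guruswami, Haeupler and Li \cite{CGHL21} proved the \emph{half-Singleton bound}: a linear code that corrects a $\delta$ fraction of insdel errors has rate at most $(1-\delta)/2+o(1)$. The study of RS-codes in this model goes back to Safavi-Naini and Wang \cite{SW02}, and the following theorem shows that they can meet the bound.

\begin{thm}[\cite{CST21}]
If $2k-1\le n$, then there is an $[n,k]_q$ RS-code with $q=O(n^{4k-2})$ that corrects $n-2k+1$ insdel errors.
\end{thm}

For $k=2$ the optimal field size is $\Theta(n^3)$ \cite{CST21,CST23}. Con, Guo, Li and Zhang \cite{CGLZ24} showed that a random RS-code corrects $(1-\eps)n-2k+1$ insdel errors once $q\ge n+2^{O(1/\eps^2)}k$. Verma, Hollanti and Tajeddine \cite{VHT26} simplified the proof and reduced the factor in front of $k$ to $2^{O(1/\eps)}$.

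Much less is known about decoding. Two-dimensional codes were treated by Singhvi \cite{Sin24} and by Fan, Kuijper and Zhu \cite{FKZ26a}. For fixed $k$, the latter authors reach the half-Singleton bound in time $O(n^{k+3})$ \cite{FKZ26b}; this approach takes exponential time at constant rate. Banerjee, Con, Wachter-Zeh and Yaakobi \cite{BCWY25} gave a reduction to list recovery, in which each coordinate is assigned the $2t+1$ received symbols closest to it. It yields the following.

\begin{thm}[\cite{BCWY25}]
There is a constant $c>0$ such that every $[n,k]_q$ RS-code can be efficiently list decoded from $t$ insdel errors whenever $tk\le cn$.
\end{thm}

At constant rate this allows only a constant number of errors. Efficient decoding up to the half-Singleton bound is listed as open in \cite{VHT26}.

For list decoding of general codes, the limit is not the half-Singleton bound. Haeupler, Shahrasbi and Sudan \cite{HSS18} used synchronization strings to construct efficiently list decodable codes of rate $1-\delta-\eps$ for $\delta n$ deletions and $O(n)$ insertions. No rate above $1-\delta$ is possible, so $1-\delta$ is the \emph{list-decoding capacity} over large alphabets. Their codes are not linear. List decodability of random linear codes was studied in \cite{LTX19}.

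In the Hamming metric, Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} recently showed that RS-codes over prime fields can be list decoded up to capacity; see also Jeronimo \cite{Jer26}. Their idea of interpolating with \emph{hidden derivatives} is an essential ingredient of our proof. Their method extends to list recovery with a constant number of candidates for each coordinate. In our setting a coordinate has $\Theta(n)$ candidates, and these may include every element of the field, so the reduction of \cite{BCWY25} retains no information at all.

\subsection{Our results}

Our main theorem says that the standard RS-code achieves list-decoding capacity for insdel errors.

\begin{restatable}{thm}{mainthm}\label{thm:main}
For every $\eps\in(0,1)$ there is a deterministic algorithm with the following guarantee. Given a prime $p$, integers $1\le k\le n\le p$ with $n\ge 2$, and a word $y$ over $\Fp$ of length at most $n/\eps$, it outputs all $f\in\Fp[X]$ of degree less than $k$ for which
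\[
\LCS\big((f(0),f(1),\ldots,f(n-1)),\,y\big)\ \ge\ k+\eps n .
\]
The running time and the number of such polynomials are at most $p^{O_\eps(\log^2 n)}$.
\end{restatable}

In particular, at rate $R$ the code can be list decoded from any fixed fraction $\delta<1-R$ of deletions, together with $\gamma n$ insertions for any constant $\gamma$. This is twice the rate that the half-Singleton bound permits for unique decoding.

The threshold $k$ is optimal, since a word of length $k-r$ is a prefix of $p^r$ codewords. A list is also unavoidable. If $f$ is nonconstant and $t<n$, then the $t+1$ distinct polynomials $f(X),f(X+1),\ldots,f(X+t)$ all have codewords containing $(f(t),\ldots,f(n-1))$.

Over prime fields of linear size, the theorem applies to \emph{every} evaluation set, provided that its elements are sorted.

\begin{cor}\label{cor:sorted}
Fix $C\ge1$ and $\eps\in(0,1)$. Consider any $[n,k]_p$ RS-code with $p\le Cn$ and evaluation points $0\le\alpha_1<\cdots<\alpha_n<p$. Given a word $y$ of length at most $n/\eps$, all codewords $c$ with $\LCS(c,y)\ge k+\eps n$ can be found in time $n^{O(\log^2 n)}$.
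\end{cor}

Next we show that some of these sorted codes have nearly optimal edit distance. For them, the list decoder is a unique decoder.

\begin{restatable}{thm}{uniquethm}\label{thm:unique}
For every $\eps\in(0,1)$ there is an integer $L=2^{O(1/\eps)}$ with the following property. Let $1\le k\le n$, and let $p$ be a prime with $Ln\le p\le 2Ln$. For each $i\in[n]$, choose $\alpha_i$ independently and uniformly from $\{(i-1)L,\ldots,iL-1\}$. With probability at least $1-2^{-n}$, the resulting $[n,k]_p$ RS-code corrects every pattern of at most $n-2k-\eps n$ insdel errors, and a deterministic algorithm decodes all such patterns in time $n^{O_\eps(\log^2 n)}$.
\end{restatable}

Thus the tradeoff between rate, radius and field size that \cite{CGLZ24,VHT26} proved combinatorially can be attained in quasi-polynomial time. To our knowledge, over fields of polynomial size, no subexponential-time decoder was known for RS-codes of any constant rate against any constant fraction of insdel errors.

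The two theorems above use the large characteristic of the field. If we settle for a smaller constant rate, a simpler and faster algorithm works over all finite fields, including binary extension fields.

\begin{restatable}{thm}{anyfieldthm}\label{thm:anyfield}
For every $\delta\in(0,1)$ there are constants $R>0$ and $L$ with the following property. For every prime power $q>Ln$ and every $1\le k\le Rn$, there is an $[n,k]_q$ RS-code that can be uniquely decoded from $\delta n$ insdel errors in deterministic time $q^{O(\log n)}$. Such a code can be sampled in time $\poly(q)$, with success probability at least $1-2^{-n}$.
\end{restatable}

\subsection{Proof idea}

The decoder never looks for the global alignment. It considers windows $f(x),\ldots,f(x+w-1)$ of length $w\approx\log n$. In a typical window, the surviving symbols appear inside a substring of $y$ of length $O(w)$. There are only $n^{O(1)}$ ways to choose such a substring and to align it partially with a window. We call these choices \emph{patterns}, and we enumerate all of them.

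We then interpolate one polynomial $Q$, whose variables stand for the values and the first few derivatives of $f$ at $X,X+1,\ldots,X+w-1$. We require that, whenever the window at $x$ fits a pattern with $s$ known symbols, the substitution of $f$ into $Q$ vanishes at $x$ to order $\mu s$, for a constant $\mu$. The degree of $Q$ is only slightly larger than $\mu w$. Each surviving symbol lies in $w$ windows, so slightly more than $k$ surviving symbols force the substitution to vanish identically.

The main point is that such a $Q$ exists. Each of the $w$ value variables is allowed $h$ different exponents. Prescribing $s$ of the values therefore divides the number of linear conditions by $h^s$. With a suitable choice of monomials in the derivatives, asking for vanishing order $\mu s$ multiplies it by only $h^{(1-\theta)s}$, for a small constant $\theta>0$. The remaining factor $h^{\theta s}$ is exponential in $w$, and for a large constant $h$ it pays for all the patterns at once.

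Interpolation in several shifts of $f$ comes from Guruswami and Rudra \cite{GR08}, who built on Parvaresh and Vardy \cite{PV05}. Logarithmically many correlated evaluations are used to handle large input lists in \cite{GUV09}. The hidden derivatives, and the restriction of both their degree and their weight, come from \cite{BCPZZ26}. What we add is the enumeration of local alignments, together with a count in which the savings from different shifts multiply.

The result is an equation that mixes shifts with derivatives. The root-finding algorithms for shifts alone \cite{GR08} and for derivatives alone \cite{Kop15} do not cover it. We determine the coefficients of $f$ from the top down, in the spirit of Roth and Ruckenstein \cite{RR00} and of the Newton polygon method for functional equations (see \cite{CF12}). We prove that along any branch of this search, all but $O(\log^2 n)$ of the coefficients are forced.

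For unique decoding, we adapt the row-exposure argument of \cite{CGLZ24,VHT26}. Here each evaluation point ranges over a set of constant size, on which a nonconstant polynomial may well be constant. The new observation is that any one polynomial behaves in this way on only a few of the sets.

\subsection{Organization}

Theorem~\ref{thm:main} and Corollary~\ref{cor:sorted} are proved in Section~\ref{sec:capacity}. Section~\ref{sec:unique} contains the proof of Theorem~\ref{thm:unique}, and Section~\ref{sec:anyfield} contains that of Theorem~\ref{thm:anyfield}. We close with open questions in Section~\ref{sec:open}.

\section{Reed--Solomon codes achieving list-decoding capacity}\label{sec:capacity}

In this section we prove Theorem~\ref{thm:main}. We fix $\eps\in(0,1)$ and a received word $y$ of length $m\le n/\eps$, and we set
\begin{equation}\label{eq:params}
\theta=\eps/8,\qquad \Lambda=\lceil 8/\eps^2\rceil,\qquad w=\lceil\log n\rceil .
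\end{equation}
Implicit constants may depend on $\eps$. We assume that $n$ is sufficiently large in terms of $\eps$, since for bounded $n$ one can try all polynomials.

\subsection{A local condition}

We first replace the condition on the LCS by conditions on short windows. This step works over any alphabet.

\begin{defi}
A \emph{pattern} of $y$ is a pair $(S,\varphi)$, where $S\subseteq\{0,\ldots,w-1\}$ has size at least $\theta w$ and $\varphi$ assigns a symbol to each element of $S$. We require that the symbols $\varphi(j)$, listed in increasing order of $j$, form a subsequence of some substring of $y$ of length at most $\Lambda w$.
\end{defi}

A pattern is determined by $S$, a starting position in $y$, and a subset of the $\Lambda w$ positions that begin there. Hence $y$ has at most
\begin{equation}\label{eq:patterns}
m\cdot 2^{(\Lambda+1)w}
\end{equation}
patterns, and they can be listed in polynomial time.

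\begin{lemma}\label{lem:windows}
Let $c=(c_0,\ldots,c_{n-1})$ be a word with $\LCS(c,y)=A$. There are a set $\mathcal X\subseteq\{0,\ldots,n-w\}$ and patterns $(S_x,\varphi_x)$ of $y$, one for each $x\in\mathcal X$, such that $c_{x+j}=\varphi_x(j)$ for all $j\in S_x$, and
\[
\sum_{x\in\mathcal X}|S_x|\ \ge\ w\,(A-\eps n/2).
\]
\end{lemma}

\begin{proof}
Choose $I_1<\cdots<I_A$ and $J_1<\cdots<J_A$ with $c_{I_r}=y_{J_r}$ for all $r$. For $0\le x\le n-w$, let
\[
S_x=\{I_r-x : x\le I_r<x+w\},\qquad \varphi_x(I_r-x)=y_{J_r}.
\]
All but at most $2w$ positions of $c$ lie in exactly $w$ of the windows $[x,x+w)$. Thus $\sum_x|S_x|\ge w(A-2w)$.

Discard every $x$ with $|S_x|<\theta w$. This decreases the sum by at most $\theta wn=\eps wn/8$.

Next, define the span of $x$ to be the difference between the largest and the smallest $J_r$ with $x\le I_r<x+w$, or $0$ if there is no such $r$. Each gap $J_{r+1}-J_r$ contributes to the span of at most $w$ windows, so the spans add up to at most $wm$. Hence at most $m/\Lambda\le\eps n/8$ values of $x$ have span at least $\Lambda w$. Discarding them decreases the sum by at most $\eps wn/8$.

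Let $\mathcal X$ consist of the remaining values. For each of them, $(S_x,\varphi_x)$ is a pattern. The bound follows because $2w\le\eps n/4$ for large $n$.
\end{proof}

\subsection{An equation for all nearby codewords}

We need several more constants, all depending only on $\eps$. Let $h$ be an integer such that
\begin{equation}\label{eq:h}
h^{\theta^2}\ge 2^{\Lambda+4},
\end{equation}
and put
\[
\mu=\lfloor(1-\theta)\,h\ln h\rfloor,\qquad \rho=\lceil(1+\theta)\,h(\ln h+2)\rceil .
\]
We will use the inequality
\begin{equation}\label{eq:mu}
(1+\eps/2)\,\mu\ \ge\ \rho+h .
\end{equation}
To verify it, note that $\theta\le1/8$ and that \eqref{eq:h} implies $\theta\ln h\ge4$. As $\eps/2=4\theta$, the left side is at least $(1+2.5\theta)h\ln h-1.5$. The right side is at most $(1+\theta)h\ln h+3.25h+1$. The difference is at least $6h-3.25h-2.5>0$.

Finally, let
\[
z=\exp(-1/h),\qquad G_d=\prod_{i=1}^{d}\frac1{1-z^i},\qquad G=\prod_{i=1}^{\infty}\frac1{1-z^i}.
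\]
The infinite product converges, so we may fix a constant $d\ge1$ with $G\le2G_d$.

We work with variables $Y_{j,i}$, where $0\le j<w$ and $0\le i\le d$. For a polynomial $Q$ in these variables and $f\in\Fp[X]$, let $Q[f]\in\Fp[X]$ be the result of the substitution
\[
Y_{j,i}\ \longmapsto\ f^{[i]}(X+j).
\]

\begin{prop}\label{prop:interpolation}
In time $\poly(n,\log p)$ one can compute a nonzero $Q\in\Fp[(Y_{j,i})]$ of degree at most $(\rho+h)w$ with the following property. If $(S,\varphi)$ is a pattern of $y$, and if $f\in\Fp[X]$ and $x\in\Fp$ satisfy $f(x+j)=\varphi(j)$ for all $j\in S$, then $(X-x)^{\mu|S|}$ divides $Q[f]$.
\end{prop}

\begin{proof}
Introduce further variables $Z_{j,i}$ for $0\le j<w$ and all $i\ge0$. Give $Y_{j,i}$ and $Z_{j,i}$ \emph{weight} $i$. The weight of a monomial is the sum of the weights of its factors, counted with multiplicity.

Let $\mathcal M_W$ be the set of monomials in the variables $Y_{j,i}$ with $1\le i\le d$ that have weight exactly $W$ and degree at most $\rho w$. Let $\tau(W)$ be the number of all monomials of weight $W$ in the variables $Z_{j,i}$ with $i\ge1$. We use the following estimates, which are proved at the end of this subsection.

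\begin{claim}\label{clm:count}
For every $W\ge0$ we have $\tau(W)\le G^wz^{-W}$. Moreover, there is an integer $W$ with $0\le W\le d\rho w$ such that
\[
|\mathcal M_W|\ \ge\ \frac{\theta}{2(d\rho w+1)}\,G_d^w\,z^{-W}.
\]
\end{claim}

Fix $W$ as in the second statement. We look for $Q$ in the span of the $h^w|\mathcal M_W|$ monomials
\[
Y_{0,0}^{a_0}\,Y_{1,0}^{a_1}\cdots Y_{w-1,0}^{a_{w-1}}\cdot M,\qquad 0\le a_j<h,\quad M\in\mathcal M_W .
\]
All of them have weight $W$ and degree at most $(\rho+h)w$.

Make the substitution
\begin{equation}\label{eq:taylor}
Y_{j,i}\ \longmapsto\ \sum_{r\ge0}\binom{i+r}{i}Z_{j,i+r}\,T^r
\end{equation}
in $Q$, and write the result as $\sum_{r\ge0}Q_r(Z)\,T^r$. The coefficients of each $Q_r$ are linear forms in those of $Q$. In \eqref{eq:taylor}, each power of $T$ raises the weight by one, so every monomial of $Q_r$ has weight $W+r$. Also, $Z_{j,0}$ occurs only in the image of $Y_{j,0}$, where it occurs linearly. Hence $Q_r$ has degree less than $h$ in each $Z_{j,0}$.

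For every pattern $(S,\varphi)$ and every $0\le r<\mu|S|$, we impose the following requirement:
\begin{equation}\label{eq:constraint}
Q_r \text{ becomes the zero polynomial after setting } Z_{j,0}=\varphi(j) \text{ for all } j\in S .
\end{equation}
This implies the stated property. Indeed, by \eqref{eq:hasse}, the coefficient of $T^r$ in $Q[f](x+T)$ is the value of $Q_r$ at $Z_{j,i}=f^{[i]}(x+j)$. If $f(x+j)=\varphi(j)$ for all $j\in S$, then this value is zero for every $r<\mu|S|$.

It remains to count linear conditions. Let $s=|S|$. After the substitution in \eqref{eq:constraint}, the polynomial $Q_r$ lies in the span of $h^{w-s}\tau(W+r)$ monomials. Since $z^{-\mu}=\exp(\mu/h)\le h^{1-\theta}$, the number of conditions from one pattern is at most
\begin{align*}
\sum_{r<\mu s}h^{w-s}\,\tau(W+r)
&\le \mu w\cdot h^{w-s}\cdot G^wz^{-W}\cdot h^{(1-\theta)s}\\
&\le \mu w\cdot 2^w\,h^{-\theta s}\cdot h^wG_d^wz^{-W}\\
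&\le \mu w\cdot 2^{-(\Lambda+3)w}\cdot h^wG_d^wz^{-W}.
\end{align*}
The second line uses $G\le2G_d$, and the third uses $s\ge\theta w$ and \eqref{eq:h}. By \eqref{eq:patterns} and Claim~\ref{clm:count}, the total number of conditions divided by the number of unknowns is at most
\[
\frac{2(d\rho w+1)}{\theta}\cdot\frac{m\,\mu w}{4^{w}}=O\left(\frac{\log^2n}{n}\right).
\]
For large $n$ this is less than $1$, so the homogeneous system has a nonzero solution.

The algorithm tries every $W\le d\rho w$ until it finds a nonzero solution. Only the terms with $r<\mu w$ are needed, and they have weight $O(w)$. By the bound on $\tau$, only $2^{O(w)}=\poly(n)$ monomials occur in the computation. Each system can therefore be written down and solved in polynomial time.
\end{proof}

\begin{cor}\label{cor:equation}
If $\deg f<k$ and $\LCS((f(0),\ldots,f(n-1)),y)\ge k+\eps n$, then $Q[f]=0$.
\end{cor}

\begin{proof}
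Apply Lemma~\ref{lem:windows} to the codeword of $f$. The elements of $\mathcal X$ are distinct in $\Fp$. By Proposition~\ref{prop:interpolation}, the number of roots of $Q[f]$, counted with multiplicity, is at least
\[
\mu w\,(k+\eps n/2)\ \ge\ (1+\eps/2)\,\mu wk\ \ge\ (\rho+h)\,wk .
\]
Here we used $k\le n$ and \eqref{eq:mu}. On the other hand, $\deg Q[f]\le(\rho+h)w(k-1)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:count}]
The first bound follows from $\sum_W\tau(W)z^W=G^w$.

For the second, pick a random monomial in the variables $Y_{j,i}$ with $1\le i\le d$. Its exponents are independent, and the exponent of $Y_{j,i}$ equals $a\ge0$ with probability $(1-z^i)z^{ia}$. A given monomial of weight $W$ is then picked with probability $z^W/G_d^w$. The expected degree is $w$ times
\begin{align*}
\sum_{i=1}^d\frac{1}{\exp(i/h)-1}
&\le\frac1{\exp(1/h)-1}+\int_1^\infty\frac{du}{\exp(u/h)-1}\\
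&\le h+h\ln\frac{1}{1-\exp(-1/h)}\\
&\le h+h\ln(2h)\ \le\ h(\ln h+2).
\end{align*}
By Markov's inequality, the degree is at most $\rho w$ with probability at least $\theta/(1+\theta)\ge\theta/2$. In that event the weight is one of $0,1,\ldots,d\rho w$. So for one of these values $W$, the probability $|\mathcal M_W|\,z^W/G_d^w$ is at least $\theta/(2(d\rho w+1))$.
\end{proof}

\subsection{Solving the equation}

We now find all low-degree solutions of $Q[f]=0$. Nothing about $Q$ is used here except its degree and its number of variables.

\begin{prop}\label{prop:roots}
Let $N=w(d+1)$, and suppose that $N\le p$, $1\le k\le p$ and $1\le D<p$. Let $Q\in\Fp[(Y_{j,i})]$ be nonzero and of degree at most $D$. Then all $f\in\Fp[X]$ of degree less than $k$ with $Q[f]=0$ can be found in deterministic time $(kp)^{O(ND)}$.
\end{prop}

We begin with a change of variables, after which shifts and derivatives act in the same way on leading terms.

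\begin{lemma}\label{lem:delta}
There are linear maps $\Delta_0,\ldots,\Delta_{N-1}$ on $\Fp[X]$ and a nonzero polynomial $P\in\Fp[V_0,\ldots,V_{N-1}]$ of degree at most $D$ such that
\[
Q[f]=P(\Delta_0f,\ldots,\Delta_{N-1}f)\quad\text{for all } f .
\]
Moreover, $\Delta_sX^t=0$ for $t<s$, and for $t\ge s$,
\[
\Delta_sX^t=\binom ts X^{t-s}+(\text{terms of degree less than } t-s).
\]
\end{lemma}

\begin{proof}
Define $\Delta_sf$ by
\[
f(X+T)\equiv\sum_{s=0}^{N-1}(\Delta_sf)(X)\,T^s \pmod{\textstyle\prod_{j=0}^{w-1}(T-j)^{d+1}} .
\]
The modulus has degree $N$ and constant coefficients. Hence $\Delta_sf$ is $f^{[s]}$ plus a fixed $\Fp$-linear combination of the $f^{[r]}$ with $r\ge N$. This gives the statements about $\Delta_sX^t$.

Consider the map that sends a polynomial in $T$ of degree less than $N$ to its Hasse derivatives of orders $0,\ldots,d$ at the points $0,\ldots,w-1$. By Hermite interpolation, it is given by an invertible $N\times N$ matrix over $\Fp$. This matrix sends $(\Delta_sf)_s$ to $(f^{[i]}(X+j))_{j,i}$. Let $P$ be the composition of $Q$ with it.
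\end{proof}

For $0\le t<k$, put
\[
v_t=\left(\binom t0,\binom t1,\ldots,\binom t{N-1}\right)\in\Fp^N .
\]
Any $N$ of these vectors are linearly independent. Indeed, for $s<N\le p$, the coefficient $\binom ts$ is a polynomial in $t$ of degree exactly $s$ over $\Fp$, and the values of $t$ are distinct modulo $p$.

Let $U$ be a new variable, which stands for $1/X$. For a polynomial $u$ of degree at most $t$, define
\[
\langle u\rangle_t=\big(U^{t-s}\,(\Delta_su)(1/U)\big)_{0\le s<N}.
\]
By Lemma~\ref{lem:delta}, the entries of this vector are polynomials in $U$. Its value at $U=0$ is $cv_t$, where $c$ is the coefficient of $X^t$ in $u$.

The search tree is defined as follows. A \emph{node} is a pair $(t,g)$, where $0\le t<k$ and $g$ is a linear combination of $X^{t+1},\ldots,X^{k-1}$. We think of $g$ as the part of $f$ that has already been chosen. The root is $(k-1,0)$. For $t\ge1$, the children of $(t,g)$ are the nodes $(t-1,g+cX^t)$ with $c\in\Fp$. To each node we attach
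\[
\Phi_{t,g}(U,V)=U^a\cdot P\Big(\big((\Delta_sg)(1/U)+U^{s-t}V_s\big)_{0\le s<N}\Big),
\qquad H_{t,g}(V)=\Phi_{t,g}(0,V).
\]
Here $a$ is the unique integer for which $\Phi_{t,g}$ lies in $\Fp[U,V]$ and is not divisible by $U$. It exists because the substitution is an invertible affine change of variables over $\Fp(U)$. Thus $H_{t,g}$ is a nonzero polynomial of degree at most $D$. We write $H^{\mathrm{top}}$ for the homogeneous part of highest degree of a nonzero polynomial $H$.

\begin{lemma}\label{lem:step}
Let $(t,g)$ be a node, and let $H=H_{t,g}$.
\begin{enumerate}
\item If $Q[g+u]=0$ for some $u$ of degree at most $t$, then $H$ is not constant.
\item Let $t\ge1$ and $c\in\Fp$, and let $H'=H_{t-1,\,g+cX^t}$. Then $\deg H'\le\deg H$. If equality holds, then
\[
H(cv_t+V)=H^{\mathrm{top}}(V)=(H')^{\mathrm{top}}(V).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, $\Phi_{t,g}(U,\langle u\rangle_t)=U^a\cdot Q[g+u](1/U)=0$. Setting $U=0$ shows that the nonzero polynomial $H$ has a zero.

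For the second part, the definitions give
\[
\Phi_{t-1,\,g+cX^t}(U,V)=U^{-a'}\,\Phi_{t,g}\big(U,\ c\langle X^t\rangle_t+UV\big)
\]
for some integer $a'$. Write
\[
\Phi_{t,g}\big(U,\ c\langle X^t\rangle_t+V\big)=\sum_bF_b(U,V),
\]
where $F_b\in\Fp[U,V]$ is homogeneous of degree $b$ in $V$. Then $F_b(0,V)$ is the part of degree $b$ of $H(cv_t+V)$. Let $b_0$ be the least $b$ for which this part is nonzero, so that $b_0\le\deg H$. We have
\[
\Phi_{t-1,\,g+cX^t}=\sum_bU^{\,b-a'}F_b(U,V).
\]
Different summands have different degrees in $V$, so each summand is itself a polynomial. Since $U$ does not divide $F_{b_0}$, it follows that $a'\le b_0$. The summands with $b>a'$ vanish at $U=0$. Therefore
\[
\deg H'\le a'\le b_0\le\deg H .
\]
Suppose that $\deg H'=\deg H$, so all these numbers are equal. From $b_0=\deg H$ we see that $H(cv_t+V)$ is homogeneous. Translation preserves the top part, so $H(cv_t+V)=H^{\mathrm{top}}(V)$. From $a'=b_0$ we get $(H')^{\mathrm{top}}=F_{b_0}(0,V)=H^{\mathrm{top}}$.
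\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:roots}]
Call a node \emph{live} if $H_{t,g}$ is not constant. The algorithm explores the tree from the root and expands only live nodes. At each live node $(0,g)$, it tests all $p$ polynomials $g+c$. By the first part of Lemma~\ref{lem:step}, it finds every solution. It remains to bound the number of live nodes.

Call a child \emph{steady} if its polynomial $H$ has the same degree as that of its parent. A step from a node to a child is \emph{forced} if the child is steady and the node has no other steady child. All other steps are \emph{free}. We claim that a path of live nodes that starts at the root contains at most $ND$ free steps.

By Lemma~\ref{lem:step}, the degree of $H$ never increases along the path. So at most $D$ steps go to a child that is not steady, and the path splits into at most $D$ segments on which the degree is constant. On each segment, $H^{\mathrm{top}}$ is one and the same homogeneous polynomial $F$, with $1\le\deg F<p$. Let
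\[
\Gamma=\{v\in\Fp^N : F(V+v)=F(V)\}.
\]
This is an additive subgroup of $\Fp^N$, and hence a subspace. It is a proper subspace. Otherwise $F(v)=F(0)=0$ for all $v\in\Fp^N$, which is impossible for a nonzero polynomial of degree less than $p$.

Suppose that a node $(t,g)$ of the segment has two steady children, given by $c\ne c'$. By Lemma~\ref{lem:step},
\[
H_{t,g}(cv_t+V)=F(V)=H_{t,g}(c'v_t+V).
\]
Hence $(c-c')v_t\in\Gamma$, and so $v_t\in\Gamma$. Any $N$ of the vectors $v_t$ are independent, so this happens for at most $N-1$ nodes of the segment. The total number of free steps is thus at most $D+D(N-1)=ND$, as claimed.

A live node with a given value of $t$ is determined by the positions of the free steps on its path and the coefficients chosen at those steps. So there are at most $k(kp+1)^{ND}$ live nodes. A polynomial of degree at most $D$ in $N$ variables has at most $2^{N+D}$ monomials. Hence each node can be processed in time polynomial in $2^{N+D}$, $k$ and $p$, and the bound on the running time follows.
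\end{proof}

We can now prove the main theorem, which we first recall.

\mainthm*

\begin{proof}
Compute $Q$ by Proposition~\ref{prop:interpolation}. By Corollary~\ref{cor:equation}, every polynomial that we have to output satisfies $Q[f]=0$. Both $N=w(d+1)$ and $D=(\rho+h)w$ are $O(\log n)$, so for large $n$ they are smaller than $p$. Proposition~\ref{prop:roots} lists all solutions of degree less than $k$ in time $(kp)^{O(ND)}=p^{O(\log^2n)}$. We compute the LCS of each corresponding codeword with $y$ by dynamic programming, and we keep those that reach $k+\eps n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sorted}]
The evaluation points are increasing, so $c_f$ is a subsequence of $(f(0),\ldots,f(p-1))$. Also $\eps n\ge(\eps/C)p$. Apply Theorem~\ref{thm:main} with block length $p$ and with $\eps/C$ in place of $\eps$, and then discard the polynomials with $\LCS(c_f,y)<k+\eps n$.
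\end{proof}

\begin{remark}
The polynomial $Q$ does not involve $X$. The same equation therefore serves every window of the codeword, and the decoder never has to decide where a piece of $y$ came from. The price is that the constant in the exponent of the running time is exponential in $\poly(1/\eps)$. We have not tried to optimize it.
\end{remark}

\section{Unique decoding up to the half-Singleton bound}\label{sec:unique}

In this section we prove Theorem~\ref{thm:unique}, restated here.

\uniquethm*

The distance bounds of \cite{CGLZ24,VHT26} are for evaluation points in random order, so they do not apply to the codes that we can decode. We prove a bound for the following construction, which is also used in Section~\ref{sec:anyfield}.

\begin{cnst}\label{cnst:blocks}
Given $\eps\in(0,1)$, set $\eta=2^{-8/\eps}$ and $L=\lceil 18/(\eps\eta^2)\rceil$. Let $1\le k\le n$, and let $\beta_0,\ldots,\beta_{Ln-1}$ be distinct elements of $\Fq$ with the following property:
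\begin{itemize}
\item[$(*)$] for every nonconstant $f$ of degree less than $k$ and every $0<j<L$, at most $k$ indices $x$ satisfy $f(\beta_x)=f(\beta_{x+j})$.
\end{itemize}
For $i\in[n]$, let $B_i=\{\beta_x:(i-1)L\le x<iL\}$ be the $i$th \emph{block}. Choose $\alpha_i\in B_i$ uniformly and independently, and take the $[n,k]_q$ RS-code with evaluation points $\alpha_1,\ldots,\alpha_n$.
\end{cnst}

\begin{lemma}\label{lem:heavy}
Let $f\ne g$ be nonconstant polynomials of degree less than $k$. There are at most $\eps n/2$ blocks on which $f$ or $g$ takes some value more than $\eta L$ times, or on which $f-g$ has more than $\eta L$ roots.
\end{lemma}

\begin{proof}
Note that $\eta L\ge2$. If $f$ takes one value $r>\eta L$ times on a block, then the block contains $\binom r2\ge\eta^2L^2/4$ pairs of points on which $f$ agrees. By $(*)$, all blocks together contain at most $Lk$ such pairs. So there are at most $4k/(\eta^2L)$ such blocks for $f$, and the same holds for $g$. The polynomial $f-g$ has more than $\eta L$ roots in at most $k/(\eta L)$ blocks. The total is at most $9k/(\eta^2L)\le\eps n/2$.
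\end{proof}

\begin{prop}\label{prop:distance}
With probability at least $1-2^{-n}$, any two distinct codewords $c,c'$ of the code in Construction~\ref{cnst:blocks} satisfy $\LCS(c,c')<2k+\eps n$.
\end{prop}

\begin{proof}
Let $\ell=\lceil2k+\eps n\rceil$. We may assume that $\ell\le n$. Fix sequences $I_1<\cdots<I_\ell$ and $J_1<\cdots<J_\ell$ in $[n]$. For $0\le r\le\ell$, let $K_r$ be the space of pairs $(f,g)$ of polynomials of degree less than $k$ that satisfy the first $r$ of the equations
\[
f(\alpha_{I_s})=g(\alpha_{J_s}),\qquad s=1,\ldots,\ell .
\]
Then $K_0\supseteq K_1\supseteq\cdots\supseteq K_\ell$ and $\dim K_0=2k$.

Reveal $\alpha_1,\alpha_2,\ldots$ in order. The indices $b_r=\max(I_r,J_r)$ are strictly increasing, so $K_{r-1}$ is known before $\alpha_{b_r}$ is revealed. At that moment, $\alpha_{b_r}$ is the only unknown point in the $r$th equation. Call step $r$ \emph{active} if some pair in $K_{r-1}$ satisfies the $r$th equation for at most $\eta L$ of the $L$ possible values of $\alpha_{b_r}$. Call it \emph{wasted} if it is active and $K_r=K_{r-1}$.

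Conditioned on $\alpha_1,\ldots,\alpha_{b_r-1}$, step $r$ is wasted with probability at most $\eta$. Whether it is wasted is determined by $\alpha_1,\ldots,\alpha_{b_r}$. Hence any fixed set of $u$ steps is entirely wasted with probability at most $\eta^u$. The probability that at least $\eps n/2$ steps are wasted is therefore at most $2^n\eta^{\eps n/2}=2^{-3n}$. There are at most $4^n$ choices of $I$ and $J$. So with probability at least $1-2^{-n}$, every choice has fewer than $\eps n/2$ wasted steps. Assume that this holds.

Suppose that $\LCS(c_f,c_g)\ge\ell$ for some $f\ne g$. Then $(f,g)\in K_\ell$ for some $I$ and $J$. Neither polynomial is constant, since otherwise the other would equal the same constant at $\ell\ge k$ points.

Consider a step $r$ that is not active. As $(f,g)\in K_{r-1}$, this pair satisfies the $r$th equation for more than $\eta L$ values of $\alpha_{b_r}$. If $I_r>J_r$, then $f$ takes one value more than $\eta L$ times on $B_{b_r}$. If $I_r<J_r$, then $g$ does. If $I_r=J_r$, then $f-g$ has more than $\eta L$ roots in $B_{b_r}$. By Lemma~\ref{lem:heavy}, at most $\eps n/2$ steps are not active.

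At most $2k$ steps have $K_r\ne K_{r-1}$. So at least $\ell-2k-\eps n/2\ge\eps n/2$ steps are wasted, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Use Construction~\ref{cnst:blocks} with $\beta_x=x\in\Fp$. If $f$ is nonconstant of degree less than $k\le p$ and $0<j<L$, then $f(X+j)-f(X)$ is a nonzero polynomial of degree less than $k$. Thus $(*)$ holds.

Assume the conclusion of Proposition~\ref{prop:distance}, and let $t=n-2k-\eps n$. By \eqref{eq:ed}, distinct codewords are at edit distance more than $2t$. Hence every word is within edit distance $t$ of at most one codeword.

Let $y$ satisfy $\ED(c_f,y)\le t$. Then $|y|\le2n$ and $\LCS(c_f,y)\ge n-t\ge k+\eps n$. The evaluation points are increasing and $p\le2Ln$. So Corollary~\ref{cor:sorted}, with $\eps/2$ in place of $\eps$, produces a list containing $c_f$ in time $n^{O(\log^2n)}$. The decoder returns the only codeword on the list that is within edit distance $t$ of $y$.
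\end{proof}

\section{A faster decoder at low rates, over every field}\label{sec:anyfield}

Large characteristic was needed to solve an equation that involves derivatives. At low rates the derivatives can be omitted, and the root-finding method of Guruswami and Rudra \cite{GR08} applies. This gives the following theorem from the introduction.

\anyfieldthm*

Let $\omega$ be a generator of $\Fq^*$. We first list decode the code with evaluation points $1,\omega,\ldots,\omega^{n-1}$.

\begin{prop}\label{prop:cyclic}
For every $\eps\in(0,1)$ there is an integer $h\ge4$ with the following property. Let $n\le q-1$ and $1\le k\le\eps n/(2h)$. Given a word $y$ over $\Fq$ of length at most $n/\eps$, one can find all $f$ of degree less than $k$ with
\[
\LCS\big((f(1),f(\omega),\ldots,f(\omega^{n-1})),\,y\big)\ge\eps n
\]
in deterministic time $q^{O(\log n)}$.
\end{prop}

\begin{proof}
Take $\theta,\Lambda,w$ as in \eqref{eq:params}, and choose $h$ with $(h/4)^\theta\ge2^{\Lambda+3}$. As before, we may assume that $n$ is large. In particular, $h\le q$.

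We look for a nonzero $Q\in\Fq[Y_0,\ldots,Y_{w-1}]$ of degree less than $h$ in each variable. For each pattern $(S,\varphi)$ of $y$, with $s=|S|$, expand $Q$ in the polynomials $Y_j-\varphi(j)$ for $j\in S$ and the variables $Y_j$ for $j\notin S$. We require every term to have degree at least $s$ in the first group. This imposes at most
\[
\binom{2s}{s}h^{w-s}\le(4/h)^s\,h^w\le2^{-(\Lambda+3)w}\,h^w
\]
linear conditions. By \eqref{eq:patterns}, the total number of conditions is at most $|y|\,4^{-w}h^w<h^w$. So $Q$ exists and can be found in polynomial time.

Let $f$ be as in the statement, and consider
\[
F(X)=Q\big(f(X),f(\omega X),\ldots,f(\omega^{w-1}X)\big).
\]
Apply Lemma~\ref{lem:windows} to the codeword of $f$. For each $x\in\mathcal X$ and $j\in S_x$, the polynomial $f(\omega^jX)-\varphi_x(j)$ vanishes at $\omega^x$. Hence $F$ vanishes at $\omega^x$ to order at least $|S_x|$. This gives at least $w\eps n/2$ roots with multiplicity, while $\deg F<whk\le w\eps n/2$. Thus $F=0$.

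The polynomial $X^{q-1}-\omega$ is irreducible over $\Fq$ (see \cite{GR08}). Let $\xi$ be a root of it in $\mathbb F_{q^{q-1}}$. Then $\xi^q=\omega\xi$, and so $f(\omega^j\xi)=f(\xi)^{q^j}$. It follows that $f(\xi)$ is a root of
\[
Q\big(Z,Z^q,\ldots,Z^{q^{w-1}}\big).
\]
Since $h\le q$, this univariate polynomial is nonzero and has degree less than $q^w$. Its roots in $\mathbb F_{q^{q-1}}$ can be found in deterministic time $q^{O(w)}$ by Berlekamp's algorithm \cite{Ber70}. Since $k\le q-1$, the value $f(\xi)$ determines $f$. We keep the polynomials that satisfy the LCS condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anyfield}]
Let $\eps=(1-\delta)/2$, and let $L$ be as in Construction~\ref{cnst:blocks}. Let $h$ be the integer that Proposition~\ref{prop:cyclic} provides for $\eps/L$, and set $R=\eps/(2h)$.

Use Construction~\ref{cnst:blocks} with $\beta_x=\omega^x$. If $f$ has degree $a$ with $0<a<k$, and $0<j<L$, then $0<aj<Ln\le q-1$. So $\omega^{aj}\ne1$, and $f(\omega^jX)-f(X)$ is a nonzero polynomial of degree $a$. Thus $(*)$ holds. By Proposition~\ref{prop:distance}, with probability at least $1-2^{-n}$, any two distinct codewords have LCS less than $2k+\eps n\le(1-\delta)n$. In that event the code corrects $\delta n$ insdel errors.

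Suppose that $\ED(c_f,y)\le\delta n$. Then $|y|\le2n$ and $\LCS(c_f,y)\ge\eps n=(\eps/L)\cdot Ln$. The word $c_f$ is a subsequence of $(f(\omega^x))_{0\le x<Ln}$. So Proposition~\ref{prop:cyclic}, applied with block length $Ln$ and with $\eps/L$ in place of $\eps$, produces a list containing $f$. We return the only polynomial on it whose codeword is within edit distance $\delta n$ of $y$.
\end{proof}

\section{Open questions}\label{sec:open}

We have shown that RS-codes over fields of linear size can be list decoded from insdel errors up to capacity, and uniquely decoded up to the half-Singleton bound, with an arbitrarily small constant gap and in quasi-polynomial time.

The first question is whether polynomial time is possible over such fields. Our interpolation step already runs in polynomial time, and the loss comes entirely from solving an equation in $\Theta(\log n)$ variables. We also do not know whether the list size in Theorem~\ref{thm:main} is polynomial.

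The code in Theorem~\ref{thm:main} is explicit, but those in Theorems~\ref{thm:unique} and~\ref{thm:anyfield} are sampled at random. A deterministic choice of one point from each block that satisfies the conclusion of Proposition~\ref{prop:distance} would make them explicit as well, with no change to the decoders.

Finally, it would be interesting to approach the half-Singleton bound in quasi-polynomial time over binary extension fields of linear size, and to decode RS-codes whose evaluation points are given in an arbitrary order.

\end{document}
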